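\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\norm}[1]{\Vert #1\Vert}

\title{Hyperbolic groups with higher property (T)\\ in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\ge 2$ we construct a torsion-free hyperbolic group of cohomological dimension $n$ whose cohomology with coefficients in any unitary representation vanishes in degrees $1,\dots,n-1$. Thus hyperbolic groups can have the higher Kazhdan property $[T_m]$ for every $m$. The vanishing comes from vector-valued inequalities on link graphs. It therefore extends to uniformly bounded representations on $L_p$-spaces and on other uniformly curved spaces, once a parameter of the construction is large. The main step is a construction, by means of labelled trees, of simplices of finite groups that have no short cycles and whose link graphs are very good expanders. We also obtain high-dimensional expanders of bounded degree without short induced cycles.

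\medskip
\noindent\textbf{Keywords.} Higher property (T); hyperbolic group; Poincar\'e inequality; systolic complex; Banach representation.
\end{abstract}

\section{Introduction}

A finitely generated group $G$ has Kazhdan's property (T) exactly when $H^1(G,\pi)=0$ for all unitary representations $\pi$. Following Bader and Sauer \cite{bader-sauer}, we say that $G$ has \emph{property $[T_m]$} if
$$H^j(G,\pi)=0\qquad\text{for all } 1\le j\le m \text{ and all unitary representations }\pi.$$
This condition was studied in \cite{dglt,bader-nowak}, and in degree two it implies stability of approximate representations \cite{dglt}. The problem addressed here is the following: \emph{is there, for every $m$, an infinite hyperbolic group with property $[T_m]$?}

The known sources of vanishing in high degrees are of higher rank. They are groups acting on Euclidean buildings and Kac--Moody buildings \cite{garland,ballmann-swiatkowski,dymara-januszkiewicz}, and arithmetic groups \cite{bader-sauer,bbbs}. For hyperbolic groups the picture is as follows.
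\begin{enumerate}
\item Property $[T_1]$ is common. It holds for random groups at densities above $1/3$ \cite{zuk}, and even above $1/4$ \cite{oppenheim-threshold}, and for certain triangles of finite groups \cite{cckw}. These examples are two-dimensional.
\item Cocompact lattices in $F_4^{(-20)}$ have $[T_3]$ \cite{bader-sauer}. Garland's method applied to hyperbolic buildings with compact simplices as chambers cannot go further, because such simplices exist only up to dimension four.
\item Simplicial hyperbolic groups exist in all dimensions, by Januszkiewicz and \'Swi\c{a}tkowski \cite{js} and Haglund \cite{haglund}; see also \cite{abjlms,osajda}. These constructions do not provide spectral gaps on links.
\end{enumerate}
We know of no earlier example with $m\ge4$. Our first result solves the problem for all $m$.

\begin{thm}\label{thm:main}
For every $n\ge 2$ there is a torsion-free hyperbolic group of cohomological dimension $n$ with property $[T_{n-1}]$.
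\end{thm}

The dimension cannot be lowered. If an infinite group with a finite classifying space of dimension $m$ had $[T_m]$, its Euler characteristic would be $1$ when computed with trivial coefficients, and $0$ when computed from $\ell_2$-Betti numbers.

We follow the approach of Nowak \cite{nowak} to the spectral method. There the eigenvalue condition on a link graph is replaced by a Poincar\'e inequality for functions with values in the Banach space of the representation. Such an inequality makes sense without orthogonality, and its constant can be followed under a change of norm. In \cite{nowak} this gives vanishing of $H^1$ for representations of hyperbolic groups on some $L_p$-spaces, and for some uniformly bounded representations. The idea was developed further in \cite{koivisto,oppenheim-angles,oppenheim-buildings,delaat-delasalle}. It leads here to the following stronger statement. The terms used in it are recalled in Sections \ref{sec:actions} and \ref{sec:poincare}.

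\begin{thm}\label{thm:banach}
Let $n\ge2$ and $k\ge7$. There is a constant $c=c(n,k)>0$ and, for every prime $q>k$, a finite connected $k$-large simplicial complex of dimension $n$ whose fundamental group $\Gamma_q$ has the following properties. The group $\Gamma_q$ is torsion-free, hyperbolic and of cohomological dimension $n$. If $\pi$ is a representation of $\Gamma_q$ on a Banach space $X$ with $\sup_g\norm{\pi_g}\le B$, then
$$H^j(\Gamma_q,\pi)=0\qquad\text{for } 1\le j\le n-1$$
in each of the following cases:
\begin{enumerate}
\item $X$ is strictly $\theta$-Hilbertian and $\log(2B)\le c\,\theta\log q$;
\item $X$ is uniformly curved and $q$ is larger than a constant depending on $n,k,X,B$.
\end{enumerate}
\end{thm}

Theorem \ref{thm:main} is the case $\theta=B=1$, with $q$ large. The first case also covers isometric representations on $L_p$ whenever $p$ and its adjoint index $p^*$ are at most $c\log q$. Some dependence of $q$ on $X$ is necessary, since every non-elementary hyperbolic group $\Gamma$ has $H^1(\Gamma,\ell_p\Gamma)\neq0$ for large $p$ \cite{bourdon-pajot}.

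The vanishing criterion that we use is a form of results of Dymara and Januszkiewicz \cite{dymara-januszkiewicz} and Oppenheim \cite{oppenheim-buildings}. We give a short proof and claim no novelty for the statement. The new part is the construction of complexes to which it applies. Hyperbolicity requires links without short cycles. In the inductive construction of \cite{js} one removes these by passing to finite covers. If the link graphs are good expanders, however, the groups met during the induction are hyperbolic Kazhdan groups, for which the required finite quotients are not available in general.

We avoid the induction by defining all the finite groups at once. They are generated by $n+1$ cyclic groups of order $q$, and their elements are distinguished by polynomial functions indexed by labelled trees. The admissible trees are restricted in two ways. Trees with two labels are small, so that two generators generate a nilpotent group of class at most $k$; this gives the spectral gap as $q\to\infty$. Trees with more labels may be much larger, so that we can join up to $k$ trees into one that detects a given short cycle.

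The use of retractions in simplices of groups comes from \cite{js,abjlms}. Coset complexes of unipotent groups were used as expanders by Kaufman and Oppenheim \cite{kaufman-oppenheim}. Our functions are discrete iterated integrals, close to the letter-linking invariants of Monroe and Sinha \cite{monroe-sinha}, and the rule for reversing an edge appears in the graph coalgebras of Sinha and Walter \cite{sinha-walter}.

\section{Actions on complexes and on Banach spaces}\label{sec:actions}

All Banach spaces are complex. Throughout, $n\ge2$ and $I=\{0,\dots,n\}$.

\subsection{Simplices of finite groups}

\begin{defin}\label{def:simplex}
A \emph{simplex action} of a group $G$ is a simplicial action on a contractible $n$-dimensional complex $Y$ with the following properties.
\begin{enumerate}
\item There is an $n$-simplex, whose vertex set we identify with $I$, such that every simplex of $Y$ is a translate of exactly one of its faces.
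\item For $K\subsetneq I$, the stabilizer $G_K$ of the face $I\setminus K$ is finite and is generated by the groups $G_i=G_{\{i\}}$, $i\in K$.
\end{enumerate}
\end{defin}

Stabilizers fix their faces pointwise, by the first condition. For $i\ne j$ put $G_{ij}=G_{\{i,j\}}$. The \emph{link graph} $L_{ij}$ is the bipartite graph with sides $G_{ij}/G_i$ and $G_{ij}/G_j$, in which $gG_i$ is joined to $gG_j$ for every $g\in G_{ij}$.

Let $\pi$ be a representation of $G$ on $X$. Denote by $C^j$ the space of alternating functions $f:I^{j+1}\to X$ such that $f(\tau)$ is fixed by $G_{I\setminus\tau}$ for every tuple $\tau$ of distinct indices. Here a tuple is identified with its set of entries. We equip $C^j$ with the supremum norm and the usual differential
$$df(i_0,\dots,i_{j+1})=\sum_s(-1)^sf(i_0,\dots,\widehat{i_s},\dots,i_{j+1}).$$
Since $Y$ is contractible and the stabilizers are finite, the chain complex of $Y$ is a projective resolution of $\CC$ over $\CC G$. Hence
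\begin{equation}\label{eq:cochains}
H^j(G,\pi)=H^j(C^*,d).
\end{equation}

\subsection{Systolic complexes}

A simplicial complex is \emph{flag} if every set of pairwise adjacent vertices spans a simplex. It is \emph{$k$-large} if it is flag and its 1-skeleton has no induced cycle of length $m$ with $4\le m<k$. Links in a $k$-large complex are $k$-large. We need the following result.

\begin{thm}[{\cite[Theorems 2.1 and 4.1]{js}}]\label{thm:js}
Let $Y$ be a connected, simply connected, finite-dimensional simplicial complex all of whose links are $7$-large. Then $Y$ is contractible and its 1-skeleton is Gromov hyperbolic.
\end{thm}

\section{Poincar\'e inequalities on links}\label{sec:poincare}

\subsection{The constant of a link graph}

Let $L$ be a finite connected bipartite graph whose degree is constant on each side. Give each side mass $1/2$, distributed uniformly. For a function $f$ on the vertices, let $Af(v)$ be the mean of $f$ over the neighbours of $v$, and let $Mf(v)$ be its mean over the side not containing $v$. Define
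$$\lambda(L,X)=\norm{A-M}_{L_2(L;X)\to L_2(L;X)}.$$
The number $\lambda(L)=\lambda(L,\CC)$ is the second eigenvalue of the random walk on a link graph $L$.

If $\lambda(L,X)<1$ and $f$ has mean zero on each side, then
$$\norm{f}\le\frac{1}{1-\lambda(L,X)}\Big(\mathbb{E}_{u\sim v}\norm{f(u)-f(v)}_X^2\Big)^{1/2},$$
because $\norm{f-Af}$ is at most the last factor. Thus $\lambda(L,X)$ controls an $X$-valued Poincar\'e inequality of the kind considered in \cite{nowak}. This operator form of the link condition is the one used in \cite{delaat-delasalle}. It has the following standard properties.

\begin{enumerate}
\item[(L1)] If $X'$ is $X$ with a norm satisfying $\norm{v}\le\norm{v}'\le B\norm{v}$, then $\lambda(L,X')\le B\lambda(L,X)$.
\item[(L2)] We have $\lambda(L,\ell_2(\Omega;X))=\lambda(L,X)$ for every non-empty set $\Omega$. In particular $\lambda(L,H)=\lambda(L)$ for a non-zero Hilbert space $H$.
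\item[(L3)] A space is \emph{strictly $\theta$-Hilbertian}, $0<\theta\le1$, if it is a complex interpolation space $[X_0,H]_\theta$ with $H$ a Hilbert space. For example, $L_p$ is strictly $\theta$-Hilbertian with $\theta=2/\max\{p,p^*\}$. Since $\lambda(L,X_0)\le2$, interpolation gives $\lambda(L,X)\le2\lambda(L)^\theta$ for such spaces.
\item[(L4)] A space $X$ is \emph{uniformly curved} \cite{pisier} if for every $\delta>0$ there is $\eta>0$ such that each operator which is contractive on $L_1$ and $L_\infty$, and has norm at most $\eta$ on $L_2$, has norm at most $\delta$ on $L_2(X)$. Applying this to $(A-M)/2$, we see that $\lambda(L,X)\to0$ as $\lambda(L)\to0$.
\end{enumerate}

\subsection{Inequalities for the stabilizers}

For the rest of this section, fix a simplex action of $G$ and an isometric representation $\pi$ on $X$. Assume that
\begin{equation}\label{eq:eps}
\lambda(L_{ij},X)\le\varepsilon\le\tfrac12\qquad\text{for all } i\neq j .
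\end{equation}
For $K\subsetneq I$ let $P_K$ be the average of $\pi$ over $G_K$. It is a contractive projection onto the $G_K$-invariant vectors. We write $P_i$ and $P_{ij}$ for the projections attached to $G_i$ and $G_{ij}$.

\begin{lem}\label{lem:commutator}
For $i\ne j$ we have $\norm{[P_i,P_j]}\le2\varepsilon$. Moreover, for every $v\in X$,
$$\norm{[P_i,P_j]v}\le4\varepsilon\max\{\norm{v-P_iv},\norm{v-P_jv}\}.$$
\end{lem}

\begin{proof}
Put $E=P_iP_j-P_{ij}$ and $E'=P_jP_i-P_{ij}$, so that $[P_i,P_j]=E-E'$. Given $v$, define $f(gG_j)=\pi_gP_jv$ on one side of $L_{ij}$, and $f=0$ on the other side. Then $(A-M)f(gG_i)=\pi_gEv$. Hence $\norm{E}\le\varepsilon$, and likewise $\norm{E'}\le\varepsilon$. This proves the first claim.

We have $EP_i=EE'$, so $Ev=E(v-P_iv)+EE'v$. Symmetrically, $E'v=E'(v-P_jv)+E'Ev$. If $a=\max\{\norm{Ev},\norm{E'v}\}$ and $b$ is the maximum in the statement, then $a\le\varepsilon b+\varepsilon a$. Thus $a\le2\varepsilon b$.
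\end{proof}

The next inequality is a Poincar\'e inequality for links of higher dimension. Its constant does not depend on the order of $G_K$.

\begin{prop}\label{prop:poincare}
Suppose that $8n(2n+1)\varepsilon\le1$. For every non-empty $K\subsetneq I$ and $v\in X$,
$$\norm{v-P_Kv}\le2n\max_{i\in K}\norm{v-P_iv}.$$
\end{prop}

\begin{proof}
Write $\Delta(v)=\max_{i\in K}\norm{v-P_iv}$. If $S$ is a product of at most $n$ of the projections $P_i$, $i\in K$, then telescoping gives $\norm{v-Sv}\le n\Delta(v)$. Consequently $\Delta(Sv)\le(2n+1)\Delta(v)$.

Let $T=\prod_{i\in K}P_i$, in any fixed order. For $j\in K$ write $T=T_1P_jT_2$. Then
$$(1-P_j)T=[T_1,P_j]P_jT_2.$$
Expanding the commutator gives at most $n$ terms $S'[P_i,P_j]S$, with $S,S'$ products as above. By Lemma \ref{lem:commutator},
$$\Delta(Tv)\le4n(2n+1)\varepsilon\,\Delta(v)\le\tfrac12\Delta(v).$$
Therefore $T^sv$ converges to a vector $w$ with $\norm{v-w}\le2n\Delta(v)$ and $\Delta(w)=0$. This vector is fixed by each $G_i$, $i\in K$, and hence by $G_K$. Since $P_KT=P_K$, we get $w=P_Kw=P_Kv$.
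\end{proof}

\section{Vanishing of cohomology}

\begin{thm}\label{thm:criterion}
There is $\varepsilon_n\in(0,1/2]$ with the following property. Let $G$ have a simplex action of dimension $n$, and let $X$ be a Banach space with $\lambda(L_{ij},X)\le\varepsilon_n$ for all $i\ne j$. Then $H^j(G,\pi)=0$ for $1\le j\le n-1$ and every isometric representation $\pi$ of $G$ on $X$.
\end{thm}

\begin{proof}
Put $c_n=(n+1)2^{n+1}$. Choose $\varepsilon=\varepsilon_n$ so that
$$8n(2n+1)\varepsilon\le1\qquad\text{and}\qquad\big(1+2n^2(n+1)\big)c_n\varepsilon\le\tfrac12.$$
Consider the operators
$$W_i=P_i(1-P_{i-1})\cdots(1-P_0),\qquad R=(1-P_n)\cdots(1-P_0).$$
They satisfy $\sum_iW_i=1-R$ and $P_iW_i=W_i$. Each factor in these products has norm at most $2$, and its commutator with any $P_l$ has norm at most $2\varepsilon$. If $P_lv=v$, it follows that
\begin{equation}\label{eq:almost}
\norm{(1-P_l)W_iv}\le c_n\varepsilon\norm{v},\qquad\norm{Rv}\le c_n\varepsilon\norm{v}.
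\end{equation}
Indeed, $(1-P_l)W_iv=[W_i,P_l]v$. For the second bound, write $R=R_1(1-P_l)R_2$; then $Rv=R_1(1-P_l)[R_2,P_l]v$.

Let $f\in C^j$ be a cocycle, where $1\le j\le n-1$. Define an alternating function on $I^j$ by
$$hf(\tau)=\sum_{i\in I}W_if(i,\tau).$$
Expanding the identity $df(i,\sigma)=0$, applying $W_i$ and summing over $i$, we obtain
$$d(hf)=f-Rf.$$
Every $\sigma\in I^{j+1}$ omits some index $l$, and $f(\sigma)$ is fixed by $P_l$. Thus $\norm{Rf}\le c_n\varepsilon\norm{f}$.

The function $hf$ need not belong to $C^{j-1}$, so we replace it by $u(\tau)=P_{I\setminus\tau}hf(\tau)$, which does. Let $l\notin\tau$. The term $W_lf(l,\tau)$ is fixed by $P_l$. For $i\neq l$, the vector $f(i,\tau)$ is fixed by $P_l$. Hence \eqref{eq:almost} gives
$$\norm{(1-P_l)hf(\tau)}\le(n+1)c_n\varepsilon\norm{f}.$$
By Proposition \ref{prop:poincare}, $\norm{hf-u}\le2n(n+1)c_n\varepsilon\norm{f}$. Since $j+1\le n$,
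$$\norm{f-du}\le\norm{Rf}+n\norm{hf-u}\le\tfrac12\norm{f},\qquad\norm{u}\le c_n\norm{f}.$$
Now $f-du$ is again a cocycle in $C^j$. Repeating the construction produces a convergent series in $C^{j-1}$ whose sum has differential $f$. The theorem follows from \eqref{eq:cochains}.
\end{proof}

\section{Groups defined by labelled trees}\label{sec:trees}

Fix $k\ge7$, a prime $q>k$ and an integer $N\ge k^n$. For Theorem \ref{thm:banach} one can take $N=k^n$; larger values are used in Section \ref{sec:other}.

\subsection{Functions attached to forests}

Let $\Lambda$ be the free product of $n+1$ copies of the additive group $\FF_q$. We write the $i$-th copy as $\{x_i(t):t\in\FF_q\}$. For $a\in I$ let $\rho_a$ be the retraction of $\Lambda$ which kills the $a$-th copy and fixes the others. These retractions commute.

By a \emph{forest} we mean a finite forest with oriented edges and with vertices labelled by $I$, in which adjacent vertices have different labels. A \emph{tree} is a non-empty connected forest, and $|T|$ is the number of vertices. Sets of vertices are regarded as induced subforests.

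For a forest $T$ and a word $g=x_{j_1}(t_1)\cdots x_{j_s}(t_s)$ define
$$F_T(g)=\sum_\varphi\ \prod_{v\in T}t_{\varphi(v)}\ \in\FF_q.$$
The sum runs over maps $\varphi:T\to\{1,\dots,s\}$ such that each vertex $v$ has label $j_{\varphi(v)}$, and $\varphi(u)<\varphi(v)$ for each edge $u\to v$. In particular $F_\emptyset=1$.

\begin{lem}\label{lem:rules}
The value $F_T(g)$ depends only on the element $g\in\Lambda$, and the following rules hold.
\begin{enumerate}
\item[(F1)] $F_T(g_0\cdots g_s)=\sum_\psi\prod_rF_{\psi^{-1}(r)}(g_r)$, where $\psi:T\to\{0,\dots,s\}$ runs over the maps that are non-decreasing along edges.
\item[(F2)] $F_{T\sqcup T'}=F_TF_{T'}$.
\item[(F3)] If $T^e$ is obtained by reversing an edge $e$, and $T-e$ by deleting it, then $F_T+F_{T^e}=F_{T-e}$.
\item[(F4)] $F_T(\rho_ag)=0$ if $a$ is a label of $T$, and $F_T(\rho_ag)=F_T(g)$ otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
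We first check the rules for words. For (F1), sort the maps $\varphi$ according to the subword $g_r$ to which each vertex is sent. Rules (F2) and (F4) are immediate. For (F3), the ends of $e$ have different labels, so $\varphi$ takes different values on them, and exactly one orientation of $e$ is respected.

If all labels of $T$ equal $j$, then $T$ has no edges, and $F_T$ takes the value $(t+t')^{|T|}$ on both $x_j(t)x_j(t')$ and $x_j(t+t')$. Otherwise it vanishes on both. Also, $F_T$ has the same value on $x_j(0)$ as on the empty word. By (F1), $F_T$ is therefore well defined on $\Lambda$.
\end{proof}

Call $S\subseteq T$ \emph{initial} if no edge goes from $T\setminus S$ to $S$. Let $M_T(g)$ be the matrix indexed by the initial subsets of $T$, whose $(S,S')$ entry is $F_{S'\setminus S}(g)$ if $S\subseteq S'$, and $0$ otherwise. By (F1), $M_T$ is a homomorphism from $\Lambda$ to a group of unitriangular matrices over $\FF_q$.

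\subsection{The finite group and its coset complex}

\begin{defin}\label{def:admissible}
A tree $T$ is \emph{admissible} if $|T|\le N$ and, for each $\ell\le n$, every subtree of $T$ with exactly $\ell$ different labels has at most $k^{\ell-1}$ vertices.
\end{defin}

Admissibility passes to subtrees and does not depend on the orientation. Up to isomorphism there are finitely many admissible trees. Let $Q$ be the image of $\Lambda$ under the direct sum of the corresponding representations $M_T$. It is a finite $q$-group. By (F2), an element $g$ is trivial in $Q$ if and only if $F_T(g)=0$ for all admissible trees $T$. Moreover, $F_T$ is a function on $Q$ whenever all components of $T$ are admissible.

By (F4) the retractions $\rho_a$ descend to $Q$. For $K\subseteq I$ let $Q_K$ be the subgroup generated by the $x_i(t)$ with $i\in K$, and put $H_a=Q_{I\setminus\{a\}}$. Then $H_a$ is the fixed subgroup of $\rho_a$, and it is preserved by all the retractions. Applying the product of the $\rho_a$ with $a\notin K$ shows that
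\begin{equation}\label{eq:intersection}
Q_K=\bigcap_{a\notin K}H_a .
\end{equation}
If $K\neq I$, the elements of $Q_K$ are distinguished by trees with labels in $K$. Hence $Q_K$ does not depend on $N$.

Let $Z$ be the simplicial complex whose vertices are the cosets $gH_a$, with $g\in Q$ and $a\in I$. We call $a$ the \emph{type} of $gH_a$. A set of vertices is a simplex if the cosets have a common element. Thus two vertices are distinct and non-adjacent exactly when the cosets are disjoint.

By \eqref{eq:intersection}, the $n$-simplices of $Z$ correspond to the elements of $Q$. The stabilizer of the simplex $\{H_a:a\notin K\}$ is $Q_K$, and its link is the analogous coset complex of $Q_K$. The $n$-simplices $g$ and $gx_i(t)$ share a face of codimension one. Hence $Z$ and all its links of positive dimension are connected.

\begin{lem}\label{lem:flag}
The complex $Z$ is flag.
\end{lem}

\begin{proof}
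By induction and translation, it suffices to show that if $gH_a$ meets each of $H_{b_1},\dots,H_{b_s}$, then it meets their intersection. The element $g'=g\rho_a(g)^{-1}$ lies in $gH_a$ and does not depend on the representative $g$. If we choose the representative in $H_{b_r}$, then $g'\in H_{b_r}$, because $\rho_a$ preserves $H_{b_r}$. So $g'$ lies in all of these subgroups.
\end{proof}

\subsection{Absence of short cycles}

The following proposition is the main step of the paper.

\begin{prop}\label{prop:paths}
Let $v_0,v_1,\dots,v_{m+1}$ be an edge path in $Z$, with $1\le m\le k$. If the cosets $v_{r-1}$ and $v_{r+1}$ are disjoint for all $1\le r\le m$, then $v_0$ and $v_{m+1}$ are disjoint.
\end{prop}

\begin{proof}
Let $i_r$ be the type of $v_r$, so that $i_r\ne i_{r+1}$. Suppose that $v_0$ and $v_{m+1}$ meet.

\emph{Step 1: a relation in $Q$.} Choose $g_r\in v_r\cap v_{r+1}$ for $0\le r\le m$, and put $f_r=g_{r-1}^{-1}g_r\in H_{i_r}$ for $1\le r\le m$. The hypothesis says that $f_r\notin H_{i_{r-1}}H_{i_{r+1}}$. Our supposition says that $f_1\cdots f_m\in H_{i_0}H_{i_{m+1}}$. Set
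$$y_r=\rho_{i_{r-1}}(f_r),\qquad z_r=\rho_{i_{r+1}}(y_r^{-1}f_r),\qquad h_r=y_r^{-1}f_rz_r^{-1}.$$
Then $y_r\in H_{i_{r-1}}\cap H_{i_r}$ and $z_r\in H_{i_r}\cap H_{i_{r+1}}$. Since the retractions commute,
\begin{equation}\label{eq:h}
h_r\in H_{i_r}\setminus\{1\},\qquad\rho_{i_{r-1}}(h_r)=\rho_{i_{r+1}}(h_r)=1 .
\end{equation}
Substituting $f_r=y_rh_rz_r$ and collecting adjacent factors, we get
\begin{equation}\label{eq:relation}
w:=u_0h_1u_1h_2\cdots h_mu_m=1,
\end{equation}
where $u_r\in H_{i_r}$ for $r\le m-1$, and $u_r\in H_{i_{r+1}}$ for $r\ge1$. We will find an admissible tree $T$ with $F_T(w)\ne0$, contradicting \eqref{eq:relation}.

\emph{Step 2: a tree for each $h_r$.} Choose an admissible tree $T_r$ with $F_{T_r}(h_r)\neq0$ and with the least possible number $d_r$ of vertices. By (F2) and minimality, the following holds for every non-empty forest $S$ with admissible components:
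\begin{equation}\label{eq:minimal}
F_S(h_r)\neq0\ \Longrightarrow\ |S|\ge d_r,\ \text{ and } S\text{ is connected if }|S|=d_r .
\end{equation}
By (F3) and \eqref{eq:minimal}, reversing an edge of $T_r$ only changes the sign of $F_{T_r}(h_r)$. We may therefore orient $T_r$ as we please.

By (F4) and \eqref{eq:h}, the label $i_r$ does not occur in $T_r$, while $i_{r-1}$ and $i_{r+1}$ both occur. Choose vertices $\alpha_r,\beta_r\in T_r$ with labels $i_{r-1}$ and $i_{r+1}$, respectively. They are allowed to coincide. Orient $T_r$ so that the path from $\alpha_r$ to $\beta_r$ is directed.

\emph{Step 3: joining the trees.} Let $T$ be the disjoint union of $T_1,\dots,T_m$ together with the new edges $\beta_r\to\alpha_{r+1}$ for $1\le r<m$. The ends of such an edge have the different labels $i_{r+1}$ and $i_r$, so $T$ is a tree in our sense.

We check that $T$ is admissible. Each $T_r$ has at most $n$ labels, so $|T|\le mk^{n-1}\le N$. Let $S$ be a subtree of $T$ with $\ell\le n$ labels. If $S$ lies in one $T_r$, there is nothing to prove. Otherwise, for each $T_r$ that it meets, $S$ contains a new edge incident to $T_r$. One end of that edge has label $i_r$. Thus $i_r$ is a label of $S$ but not of $T_r$, and the subtree $S\cap T_r$ has at most $\ell-1$ labels. It follows that $|S|\le mk^{\ell-2}\le k^{\ell-1}$.

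\emph{Step 4: computing $F_T(w)$.} Number the factors in \eqref{eq:relation} from $0$ to $2m$, so that $u_r$ has position $2r$ and $h_r$ has position $2r-1$. Expand $F_T(w)$ by (F1), and consider a map $\psi$ whose term is non-zero. By (F4), $\psi$ cannot send a vertex with label $a$ to the position of a factor in $H_a$. Also, $\psi$ is non-decreasing along the sequence $\alpha_1,\beta_1,\alpha_2,\dots,\alpha_m,\beta_m$.

We claim that $\psi(\alpha_r)\ge2r-1$. For $r=1$ this holds because $\alpha_1$ has label $i_0$ and $u_0\in H_{i_0}$. If it holds for some $r<m$, then $\psi(\alpha_{r+1})\ge2r-1$. The vertex $\alpha_{r+1}$ has label $i_r$, and $h_r,u_r\in H_{i_r}$. This excludes the positions $2r-1$ and $2r$, so $\psi(\alpha_{r+1})\ge2r+1$.

In the same way $\psi(\beta_r)\le2r-1$, by descending induction. Indeed, $\beta_m$ has label $i_{m+1}$ and $u_m\in H_{i_{m+1}}$. For $r<m$, the vertex $\beta_r$ has label $i_{r+1}$, and $u_r,h_{r+1}\in H_{i_{r+1}}$.

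Consequently, both $\alpha_r$ and $\beta_r$ belong to $S_r=\psi^{-1}(2r-1)$. By \eqref{eq:minimal}, $|S_r|\ge d_r$. Since $\sum_rd_r=|T|$, equality holds for every $r$, and no vertex is sent to an even position. By \eqref{eq:minimal} again, $S_r$ is connected. The only edges leaving $T_r$ lead to $\beta_{r-1}\in S_{r-1}$ and $\alpha_{r+1}\in S_{r+1}$. Hence $S_r\subseteq T_r$, and so $S_r=T_r$.

Only one term of the expansion survives, and
$$F_T(w)=\prod_{r=1}^mF_{T_r}(h_r)\neq0.\qedhere$$
\end{proof}

\begin{cor}\label{cor:large}
The complex $Z$ is $k$-large.
\end{cor}

\begin{proof}
It is flag by Lemma \ref{lem:flag}. An induced cycle of length at least $4$ and less than $k$ would give a path as in Proposition \ref{prop:paths} with $v_0=v_{m+1}$.
\end{proof}

\subsection{The spectral gap}

Let $L_{ij}$ be the coset graph of $Q_{\{i,j\}}$ with respect to $Q_{\{i\}}$ and $Q_{\{j\}}$. The proof below ends with the multiplicity argument of Sarnak and Xue \cite{sarnak-xue}.

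\begin{prop}\label{prop:gap}
There are constants $C\ge1$ and $\gamma>0$, depending only on $k$, such that $\lambda(L_{ij})\le Cq^{-\gamma}$ for all $i\neq j$.
\end{prop}

\begin{proof}
Put $U=Q_{\{i,j\}}$. Decomposing the regular representation of $U$, we see that it is enough to bound $\norm{P_iP_j}$ in each non-trivial irreducible unitary representation $\sigma$ of $U$. Here $P_i$ and $P_j$ are the averages over the two generating subgroups. If $\dim\sigma=1$, one of them is zero. Otherwise $\dim\sigma\ge q$, as $U$ is a $q$-group. We assume the latter.

\emph{The Lie algebra.} The group $U$ is faithfully represented by the sum of the $M_T$, over admissible trees $T$ with labels in $\{i,j\}$. These trees have at most $k$ vertices. In this representation $x_i(t)=\exp(tE_i)$, where $E_i$ has entry $1$ at $(S,S')$ if $S'$ is obtained from $S$ by adding one vertex with label $i$, and entry $0$ elsewhere. The same holds for $j$. Any product of $k+1$ of the matrices $E_i,E_j$ is zero.

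Let $\mathfrak g$ be the Lie algebra over $\FF_q$ generated by $E_i$ and $E_j$, and let $D=\dim\mathfrak g\le2^{k+1}$. Since $q>k$, the Baker--Campbell--Hausdorff formula shows that $\exp\mathfrak g$ is a group containing $U$. Thus $|U|\le q^D$.

The space $\mathfrak g$ is spanned by the brackets $[B_1,[B_2,\dots,[B_s,B]\dots]]$, with $s<k$ and all entries in $\{E_i,E_j\}$. Such a bracket is the coefficient of $t_1\cdots t_s$ in $gBg^{-1}$, where $g=\exp(t_1B_1)\cdots\exp(t_sB_s)$. This polynomial has degree less than $q$, so its coefficients lie in the span of its values over $\FF_q$. We can therefore find $D$ linearly independent matrices $g_rB^{(r)}g_r^{-1}$, $1\le r\le D$, where $B^{(r)}\in\{E_i,E_j\}$ and each $g_r$ is a product of at most $k$ elements of the form $x_i(t)$ or $x_j(t)$.

\emph{A word map.} Put $b=(2k+1)D$ and consider
$$\Phi(t_1,\dots,t_{2b})=x_i(t_1)x_j(t_2)\cdots x_i(t_{2b-1})x_j(t_{2b}).$$
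Its entries are polynomials of degree at most $k$. By inserting trivial factors, we can choose a point $t\in\FF_q^{2b}$ at which this word spells
$$\prod_{r=1}^Dg_r\exp(0\cdot B^{(r)})\,g_r^{-1}.$$
At this point, the partial derivatives of $\Phi$ with respect to the $D$ middle parameters are the matrices $g_rB^{(r)}g_r^{-1}$. Hence some $D\times D$ minor $J(t)$ of the Jacobian of $\Phi$ is a non-zero polynomial, of degree at most $kD$.

Let $\nu$ be the law of $\Phi(t)$ for uniformly distributed $t\in\FF_q^{2b}$. Write $\nu=\nu_0+\nu_1$, according as $J(t)=0$ or $J(t)\ne0$. By the Schwartz--Zippel lemma, $\nu_0$ has mass at most $kD/q$.

Fix $g\in U$ and the values of the $2b-D$ variables not selected for the minor. The solutions of $\Phi(t)=g$ with $J(t)\ne0$ are non-singular solutions of $D$ equations of degree at most $k$ in $D$ unknowns. By B\'ezout's inequality for isolated solutions, there are at most $k^D$ of them. Thus $\nu_1(g)\le k^Dq^{-D}$.

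\emph{Conclusion.} The Plancherel formula gives
$$q\,\norm{\sigma(\nu_1)}^2\le\dim\sigma\cdot\norm{\sigma(\nu_1)}_{HS}^2\le|U|\sum_g\nu_1(g)^2\le k^D .$$
Since $\sigma(\nu)=(P_iP_j)^b$, we obtain
$$\norm{P_iP_j}^{2b}=\norm{(P_iP_jP_i)^b}\le\norm{\sigma(\nu)}\le\frac{kD}{q}+\sqrt{\frac{k^D}{q}}.$$
Both $D$ and $b$ are bounded in terms of $k$, and the claim follows.
\end{proof}

\section{Hyperbolic groups}

\begin{proof}[Proof of Theorem \ref{thm:banach}]
Let $Z$ be the complex of Section \ref{sec:trees} with $N=k^n$. Let $Y$ be its universal cover and $\Gamma_q=\pi_1(Z)$. By Corollary \ref{cor:large} and Theorem \ref{thm:js}, $Y$ is contractible and has a hyperbolic 1-skeleton. Hence $\Gamma_q$ is hyperbolic, and $Z$ is a finite classifying space for it. In particular $\Gamma_q$ is torsion-free, of cohomological dimension at most $n$.

Let $G$ be the group of all lifts to $Y$ of the automorphisms of $Z$ given by $Q$. There is an exact sequence
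$$1\to\Gamma_q\to G\to Q\to1 .$$
The group $G$ preserves types and is transitive on $n$-simplices. Fix a lift of the simplex $\{H_a:a\in I\}$. An element of $Q$ fixing a face of this simplex has a unique lift fixing the corresponding face in $Y$. Thus the stabilizers $G_K$, $K\subsetneq I$, map isomorphically onto the groups $Q_K$, compatibly with inclusions. So we have a simplex action of $G$, and its link graphs are those of Proposition \ref{prop:gap}.

We next determine the dimension. The functions $F_T$ attached to one-vertex trees are homomorphisms $Q\to\FF_q$. Composing their sum with a non-trivial character of $\FF_q$ gives a character $\chi$ of $G$ that is non-trivial on every $G_i$ and trivial on $\Gamma_q$. For this representation $C^{n-1}=0$ and $C^n=\CC$, so $H^n(G,\chi)\neq0$. Restriction to a subgroup of finite index is injective on cohomology with complex coefficients. Therefore $H^n(\Gamma_q,\CC)\ne0$, and $\Gamma_q$ has cohomological dimension $n$.

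Finally, let $\pi$ be a representation of $\Gamma_q$ on $X$ with $\sup_g\norm{\pi_g}\le B$. It is isometric on the space $X'$ given by the equivalent norm $\norm{v}'=\sup_g\norm{\pi_gv}$. The induced representation of $G$ is isometric on $\ell_2(Q;X')$, and it has the same cohomology as $\pi$ by Shapiro's lemma. By (L1) and (L2),
$$\lambda\big(L_{ij},\ell_2(Q;X')\big)\le B\,\lambda(L_{ij},X).$$
Theorem \ref{thm:criterion} gives the required vanishing as soon as the right side is at most $\varepsilon_n$ for all $i\ne j$.

If $X$ is strictly $\theta$-Hilbertian, the right side is at most $2BCq^{-\gamma\theta}$, by (L3) and Proposition \ref{prop:gap}. This is at most $\varepsilon_n$ whenever $\log(2B)\le c\,\theta\log q$, where
$$c=\frac{\gamma}{1+\log_2(C/\varepsilon_n)} .$$
If $X$ is uniformly curved, the right side tends to $0$ as $q\to\infty$, by (L4) and Proposition \ref{prop:gap}.
\end{proof}

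\begin{rem}
The proof does not cover all superreflexive spaces, because it uses the implication in (L4). We also do not claim that the groups $\Gamma_q$ are residually finite. Proposition \ref{prop:paths} separates only those elements that are represented by short paths.
\end{rem}

\section{Other applications}\label{sec:other}

\subsection{High-dimensional expanders without short cycles}

Weight each edge of a pure complex by the number of top-dimensional simplices containing it. The complex is a \emph{local spectral $\eta$-expander} if the random walk on its 1-skeleton, and on the 1-skeleton of each link of positive dimension, has second eigenvalue at most $\eta$.

\begin{cor}
For every $n\ge2$, $k\ge7$ and $\eta>0$ there is an infinite family of finite $n$-dimensional complexes of bounded degree that are $k$-large local spectral $\eta$-expanders.
\end{cor}

\begin{proof}
Fix $q$ and let $N\to\infty$ in Section \ref{sec:trees}. The complexes $Z$ are $k$-large, and their vertex links do not depend on $N$. These complexes and their links of positive dimension are connected. The one-dimensional links have second eigenvalue at most $\lambda=Cq^{-\gamma}$. If $(n-1)\lambda<1$, Oppenheim's descent theorem \cite{oppenheim-descent} shows that $Z$ is a local spectral $\lambda/(1-(n-1)\lambda)$-expander. For large $q$ this number is at most $\eta$.

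It remains to see that $|Q|\to\infty$. For $1\le s\le N$, let $T_s$ be the directed path with $s$ vertices labelled $0,1,\dots,n,0,1,\dots$. Let $w_s$ be the product of the elements $x_i(1)$ along the same sequence of labels. A subpath of $T_s$ with $\ell\le n$ labels has $\ell$ vertices, so $T_s$ is admissible. We have $F_{T_s}(w_s)=1$ and $F_{T_s}(w_r)=0$ for $r<s$. Thus $w_1,\dots,w_N$ are distinct in $Q$.
\end{proof}

\subsection{Stability}

De Chiffre, Glebsky, Lubotzky and Thom \cite{dglt} proved that a finitely presented group $\Gamma$ is Frobenius stable if $H^2(\Gamma,\pi)=0$ for all unitary $\pi$. This means that every asymptotic homomorphism from $\Gamma$ to unitary groups, with defect tending to zero in the unnormalized Hilbert--Schmidt norm, is asymptotic to a sequence of representations. Theorem \ref{thm:main} gives the following.

\begin{cor}
For every $n\ge3$ there is a torsion-free hyperbolic Kazhdan group of cohomological dimension $n$ which is Frobenius stable.
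\end{cor}

\end{document}
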